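\documentclass[reqno,12pt]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\def\Z{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\KK{{\mathbb K}}
\def\FF{{\mathbb F}}
\def\TT{{\mathbb T}}
\def\A{{\mathcal A}}
\def\OO{{\mathcal O}}
\def\NN{{\mathcal N}}
\def\g{{\mathfrak g}}
\def\mS{{\mathfrak S}}
\def\bi{{\mathbf i}}
\def\bs{{\mathbf s}}
\def\be{{\mathbf e}}
\def\bff{{\mathbf f}}
\def\bl{{\boldsymbol \ell}}
\def\ib{{\bar\imath}}
\def\Gr{{\rm Gr}}
\def\tGr{\widetilde{\rm Gr}{}}
\def\tX{{\widetilde X}}
\def\tF{{\widetilde{\mathbb F}}}
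\def\Waff{W_{\rm aff}}
\def\Uq{U_q'(\hat{\mathfrak g})}
\def\ve{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\title[Cluster nature of quantum affine $R$-matrices]
{On quantum geometric crystals and the cluster nature of quantum affine $R$-matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{13F60, 17B37, 14M15}

\begin{abstract}
For every simple Lie algebra $\g$ we construct a cluster structure on products of fundamental orbits in the affine Grassmannian, and show that the geometric $R$-matrix for any two Dynkin nodes is a sequence of mutations. Its quantization satisfies the Yang--Baxter relation and commutes with an action of $\Uq$. The corresponding quantum upper cluster algebra is the direct sum of the tensor products of Kirillov--Reshetikhin modules of all levels, and the $R$-matrices of these modules are its commutation relations.
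\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\g$ be a simple Lie algebra and $\Uq$ its untwisted quantum affine algebra. A Kirillov--Reshetikhin (KR) module $W^{k,\ell}(a)$ is specified by a node $k$ of the Dynkin diagram of $\g$, a level $\ell\ge0$ and a spectral parameter $a$. Two KR modules are exchanged by a linear map, the {\it quantum $R$-matrix}. For $\g=\mathfrak{sl}_n$ the crystal limit of this map is the tropicalization of a birational map, the {\it geometric $R$-matrix}; see \cite{Yam} for $k=1$ and \cite{Fri} for arbitrary $k$. Geometric $R$-matrices for $k=1$ in most other classical types were found in \cite{KNO10}.

For $\g=\mathfrak{sl}_n$ and $k=1$, Inoue, Lam and Pylyavskyy \cite{ILP} factored the geometric $R$-matrix into cluster mutations and used this to quantize it. They left open what the `quantum geometric crystals' on which their map acts should be. In their overview of the subject, this map and the quantum $R$-matrix are connected only through limits. In this paper we construct the cluster structure and its quantization for every $\g$ and all nodes, and we show that the quantum $R$-matrix of any two KR modules is computed by the resulting quantum mutations.

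\subsection{Cluster $R$-matrix}
Fix nodes $k_1,\dots,k_m$ and spectral parameters $c_1,\dots,c_m$. Our geometric crystal $X_j$ is an open subset of the orbit of the fundamental coweight $\varpi_{k_j}^\vee$ in the affine Grassmannian. Its points are rational loops with one singularity, and the geometric $R$-matrix refactors a product of two such loops in the opposite order.

Our first main result (Theorems \ref{thm:equiv} and \ref{thm:seed}) is that the product of these orbits has a cluster structure which does not depend on the order of the factors, and that {\it every geometric $R$-matrix is a sequence of mutations}. The seed has one frozen vertex for each node of the affine Dynkin diagram. The proof gives an explicit sequence of local moves.

The charts we start from are indexed by reduced words of translations, as Kashiwara, Nakashima and Okado \cite{KNO08} proposed; see \cite{Dec} for recent work on cominuscule nodes. The crystal structure comes from the unipotent crystals of Berenstein and Kazhdan \cite{BK}, and our stratification of the orbits is modelled on positroid varieties \cite{KLS,HL}. The generalization of \cite{ILP} in \cite{IIO,GS} goes in a different direction: there $\mS_m$ is replaced by another Weyl group.

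\subsection{Quantum geometric crystals}
Fock--Goncharov quantization turns $X_j$ into a skew field $\FF_j$. Our second main result is that the geometric $R$-matrices quantize to isomorphisms of skew fields satisfying the Yang--Baxter relation (Theorem \ref{thm:YB}). When all the nodes are equal we determine the full skew field of invariants (Corollary \ref{cor:inv}). The functions defining the geometric crystal quantize to elements $E_i,F_i,\Gamma_i$ which obey a twisted form of the Drinfeld--Jimbo relations (Theorem \ref{thm:rel}), and $q$-commutators with them give an action of $\Uq$ (Corollary \ref{cor:action}). We call this structure a {\it quantum geometric crystal}. It is an affine counterpart of the cluster realizations of $U_q(\g)$ in \cite{SS,Ip,GS,She}. We follow \cite{GS} in quantizing a function in a chart where it is a monomial.

\subsection{Quantum $R$-matrix}
After adding one $\tau$-function $\Delta_j$ for each factor we obtain a $\Z^m$-graded quantum upper cluster algebra $\A$. Our third main result (Theorem \ref{thm:KR}) is an isomorphism of $\Uq$-modules
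$$
\A\;\cong\bigoplus_{\ell_1,\dots,\ell_m\ge0}W^{k_1,\ell_1}(a_1)\otimes\cdots\otimes W^{k_m,\ell_m}(a_m),
$$
where $a_j$ is a multiple of $c_j$. The isomorphism is given by multiplication in $\A$, and the factors may be multiplied in any order. Comparing two orders gives the quantum $R$-matrix (Corollary \ref{cor:R}).

For $\g=\mathfrak{sl}_n$ and $m=1$ the orbit is a Grassmannian, whose classical and quantum coordinate rings are known to be cluster algebras \cite{Sco,GL}. A related realization of some prefundamental modules on quantum unipotent coordinate rings is given in \cite{JKP}. We do not treat twisted affine types or tropicalization, and we do not address whether $\A$ is generated by cluster variables.

\medskip
{\bf Outline.}
In \S\ref{sec:clust} we recall mutations and their quantization, in a form where the seed is read off from the divisors of a variety. In \S\ref{sec:geom} we define the geometric crystals and the geometric $R$-matrix. In \S\ref{sec:clR} we construct charts and state the results on the cluster structure. In \S\ref{sec:quant} we quantize, and in \S\ref{sec:KR} we identify the KR modules and their $R$-matrices. The longer proofs for \S\ref{sec:geom} and \S\ref{sec:clR} are in \S\ref{sec:proof}.

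\section{Cluster algebra preliminaries}\label{sec:clust}

\subsection{Charts and mutation}
We adopt the point of view of Gross, Hacking and Keel \cite{GHK}. Let $c_1,\dots,c_m$ be indeterminates and let $\Bbbk$ be an algebraic closure of $\QQ(c_1,\dots,c_m)$. Let $Y$ be a smooth irreducible variety over $\Bbbk$ whose regular functions separate points. We identify prime divisors with valuations of $\Bbbk(Y)$.

A {\it coordinate system} is a pair $\theta=(M,\omega)$. Here $M\subset\Bbbk(Y)^\times$ is the group of Laurent monomials in the $c_j$ and in the coordinates of a torus birational to $Y$, and $\omega\colon M\times M\to\QQ$ is a skew-symmetric bilinear form with $\omega(c_j,c_{j'})=0$. We call $\theta$ a {\it chart} if every prime divisor of the torus is a prime divisor of $Y$. An injective morphism from a torus of dimension $\dim Y$ is an open embedding, so it gives a chart.

A {\it direction} is a monomial $y\in M$ which is primitive modulo the $c_j$, such that $\omega(y,c_j)=0$ for all $j$ and $\omega(y,M)=2d_y\Z$ for a positive integer $d_y$. Put $y^\vee=\omega(y,\cdot)/2d_y$. The {\it mutation} $\mu_y\theta$ is the coordinate system whose monomials are
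\begin{equation}\label{eq:mut}
\mu_y(f)=f\,(1+y)^{y^\vee(f)},\qquad f\in M,
\end{equation}
with the form transported from $M$. The two tori have the same prime divisors, except for the divisor $1+y=0$ of each. Let $\nu_y$ denote this divisor of the new torus. Thus $\nu_y=-y^\vee$ on $M$, and $\nu_y(1+y)=1$.

The {\it seed} $\bs(\theta)$ of a chart is the set of directions $y$ such that $\mu_y\theta$ is a chart, or equivalently such that $\nu_y$ is a divisor of $Y$.

\begin{lem}\label{lem:seed}
The map $y\mapsto\nu_y$ is injective. For $y\in\bs(\theta)$, the seed of $\mu_y\theta$ consists of $y^{-1}$ and the elements
\begin{equation}\label{eq:ymut}
u'=\begin{cases}u\,(1+y)^{y^\vee(u)}&y^\vee(u)\ge0,\\ u\,(1+y^{-1})^{y^\vee(u)}&y^\vee(u)\le0,\end{cases}
\qquad u\in\bs(\theta)\setminus\{y\}.
\end{equation}
\end{lem}

\begin{proof}
For directions $u$ and $y$, the function $1+y$ vanishes on the hypersurface $u=-1$ only if $y=u^{\pm1}$. This gives the injectivity. Since $f\mapsto fy^{y^\vee(f)}$ is an isometry, replacing $1+y$ by $1+y^{-1}$ in \eqref{eq:mut} does not change $\mu_y\theta$. In particular $\mu_{y^{-1}}\mu_y\theta=\theta$.

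We claim that $y^{-1}\notin\bs(\theta)$. Write a regular function as $\sum f_r$, where $y^\vee=r$ on the monomials of $f_r$. If it is regular along both $\nu_y$ and $\nu_{y^{-1}}$, then $(1+y)^{|r|}$ divides $f_r$. Such functions cannot separate the points of the divisor $1+y=0$ of $\theta$, which proves the claim.

Now let $u\in\bs(\theta)\setminus\{y\}$. Choose coordinates $u,x,x_3,\dots$ with $u^\vee(x)=-1$ and $u^\vee(x_r)=0$. Then $\nu_u$ is the exceptional divisor of the blow-up of $x=1+u=0$. If $y^\vee(u)\ge0$, then $1+y$ is a unit at the generic point of this center. So \eqref{eq:mut} is a local isomorphism there. It takes the center to the corresponding center for $u'$, because $u'=u$ on $x=0$. Hence $\nu_u=\nu_{u'}$. If $y^\vee(u)\le0$ we use $1+y^{-1}$ instead. This proves one inclusion, and mutating back gives the other.
\end{proof}

Formula \eqref{eq:ymut} is the mutation of $y$-seeds with the skew-symmetrizable exchange matrix $b_{yu}=-y^\vee(u)$. From now on we assume that the elements of $\bs(\theta)$ are multiplicatively independent. The charts obtained from $\theta$ by mutations form the {\it atlas} of $\theta$. By a {\it cluster monomial} we mean a regular function on $Y$ which is a monomial in some chart of the atlas.

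\subsection{Fock--Goncharov quantization}\label{ssec:FG}
Fix an even integer $D$ such that $D\omega/2$ is integral. The quantum torus $\TT_\theta$ is the $\QQ(q^{1/D})$-algebra with basis $[f]$, $f\in M$, and product
$$
[f][g]=q^{\omega(f,g)/2}[fg].
$$
The quantum mutation \cite{FG09} identifies the skew fields of fractions of $\TT_{\mu_y\theta}$ and $\TT_\theta$ by
\begin{equation}\label{eq:qmut}
[\mu_y(f)]=[f]\prod_{r=1}^{y^\vee(f)}\bigl(1+q^{(2r-1)d_y}[y]\bigr)\qquad\text{for } y^\vee(f)\ge0.
\end{equation}
The order of vanishing of the coefficients at $q^{1/D}=1$ defines a valuation of the skew field. By \eqref{eq:qmut} it is the same for all charts. We call the residue of an element its {\it classical limit}.

\begin{thm}\label{thm:known}
\begin{enumerate}
\item If a sequence of mutations returns the set of functions $\bs(\theta)$ to itself, then it returns $\theta$ to itself, and the composite of the quantum mutations is the identity. Hence all charts of the atlas have the same skew field.
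\item If $f\in M$ and $y^\vee(f)\le0$ for all $y\in\bs(\theta)$, then $[f]$ lies in the quantum torus of every chart of the atlas.
\end{enumerate}
\end{thm}

\begin{proof}
These are standard. Since the seed is independent, we may enlarge $M$ so that $(y^\vee)_y\colon M\to\Z^{\bs(\theta)}$ is surjective. The $\TT_\theta$ are then the tori of a quantum cluster algebra in the sense of \cite{BZ}. Part (1) follows from the synchronicity of $x$- and $y$-patterns \cite{Nak} and the equality of the classical and quantum exchange graphs \cite[Theorem 6.1]{BZ}; compare \cite[\S2.4]{ILP}. Part (2) is the quantum Laurent phenomenon \cite[Corollary 5.2]{BZ}.
\end{proof}

The next lemma is a variant of a result of Tran \cite{Tra}.

\begin{lem}\label{lem:newton}
Let $f$ be a cluster monomial. In every chart of the atlas, $[f]$ is a Laurent polynomial with the same Newton polytope as $f$, and with coefficient $1$ at each vertex. In particular $[f]$ does not depend on the chart used to define it.
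\end{lem}

\begin{proof}
We have $y^\vee(f)=-\nu_y(f)\le0$, so Theorem \ref{thm:known}(2) applies. Fix a chart $(M',\omega')$ and a total order on the group $M'$. We claim that for each chart $(M,\omega)$ there is an isometry $L\colon M\to M'$ such that $g\in M$ has leading term $L(g)$ and $[g]$ has leading term $[L(g)]$. Indeed, by \eqref{eq:mut} and \eqref{eq:qmut} this persists under $\mu_y$, with $L(\mu_y g)=L(g)$ if $L(y)<1$ and $L(\mu_yg)=L(gy^{y^\vee(g)})$ if $L(y)>1$. Every vertex of a Newton polytope is the leading monomial for some order.
\end{proof}

\section{Geometric $R$-matrix}\label{sec:geom}

\subsection{Loop groups}
We refer to \cite{Kum,Zhu} for the background. Let $G$ be a split connected reductive group with connected center, whose derived group is simply connected with Lie algebra $\g$. An example is $GL_n$. Let $T$ be a maximal torus, $N^\pm$ opposite maximal unipotent subgroups, and $W$ the Weyl group. For each node $k$ fix a fundamental weight $\varpi_k$ and a fundamental coweight $\varpi_k^\vee$ of $T$.

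Let $I\ni0$ be the set of nodes of the affine diagram, $(a_{ii'})$ its Cartan matrix, $Q=\bigoplus_{i\in I}\Z\alpha_i$ its root lattice, and $\delta\in Q$ the null root. We view $\delta$ as the trivial character of $T$. The invariant form vanishes on $\delta$ and on characters of $G$, and is normalized by $(\alpha_i,\alpha_i)=2d_i$ and $\min d_i=1$. Put $q_i=q^{d_i}$.

Let $LG=G(\Bbbk[z^{\pm1}])$ and let $\phi_i\colon SL_2\to LG$, $i\in I$, be the standard homomorphisms. Put
$$
x_i(t)=\phi_i\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
x_i^-(t)=\phi_i\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad
n_i(t)=\phi_i\begin{pmatrix}0&t\\-1/t&0\end{pmatrix},
$$
and $x_\ib(t)=x_i^-(1/t)$, $\dot s_i=n_i(1)$. Then $n_i(t)=\alpha_i^\vee(t)\dot s_i$, and
\begin{align}
x_i(t)&=x_\ib(t)\,n_i(t)\,x_\ib(t),\label{eq:flip}\\
x_i(s)\,x_\ib(t)&=x_\ib(t(1+y))\,x_i(s(1+y))\,\alpha_i^\vee(1+y),\qquad y=s/t.\label{eq:swap}
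\end{align}
For $v$ in the affine Weyl group $\Waff$, let $\dot v$ be the product of the $\dot s_i$ along a reduced word.

Let $\NN\subset LG$ be generated by the normalizer of $T$ and the loops $z^\lambda$, where $\lambda$ is a cocharacter. The extended affine Weyl group $\NN/T$ acts on $Q$, with $z^\lambda(\beta)=\beta+\langle\beta,\lambda\rangle\delta$. There is a unique $w_\lambda\in\Waff$ such that $w_\lambda z^\lambda$ has length zero. This element of length zero permutes $I$ and depends only on $W\lambda$. For each root $\alpha$ of $\g$ with $\langle\alpha,\lambda\rangle>0$, the lowest $\langle\alpha,\lambda\rangle$ positive roots in $\alpha+\Z\delta$ are inversions of $w_\lambda$, that is, they are made negative by $w_\lambda$. There are no other inversions. Write $\tau_k=w_\lambda z^\lambda$ for $\lambda\in W\varpi_k^\vee$.

\begin{lem}\label{lem:sign}
There is a sign $o_k$ such that $\dot\tau_k=\dot w_\lambda(o_kz)^\lambda$ is independent of $\lambda\in W\varpi_k^\vee$, and $\dot\tau_k\phi_i\dot\tau_k^{-1}=\phi_{\tau_k(i)}$ for all $i\in I$.
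\end{lem}

See \S\ref{ssec:sign} for the proof.

Let $\hat U^+$ (resp.\ $\hat U^-$) be the group of loops in $G(\Bbbk(z))$ which are regular at $0$ (resp.\ $\infty$) with value in $N^+$ (resp.\ $N^-$). Put $U^\pm=\hat U^\pm\cap LG$. We have $G(\Bbbk(z))=\hat U^\pm LG$, and the Birkhoff decomposition $LG=\bigsqcup_{n\in\NN}U^-nU^+$. Hence every point $p\in G(\Bbbk(z))/LG$ has a representative
\begin{equation}\label{eq:rep}
g\in\hat U^+\cap\hat U^-n(p)
\end{equation}
for a unique $n(p)\in\NN$. The class of $n(p)$ in $\NN/T$ is the {\it type} of $p$. We call $p$ {\it generic} if its type has length zero. In this case $n(p)$ normalizes $\hat U^\pm$, and the representative $g=g(p)$ is unique.

\begin{lem}\label{lem:type}
Let $v\in\Waff$ and $w\in\NN/T$ satisfy $\len(vw)=\len(w)-\len(v)$. Let $p$ range over the points of type $w$, and $u$ over $U^v=U^+\cap U^-T\dot vU^-$. Then $(u,p)\mapsto up$ is injective, and $n(up)=n\cdot n(p)$ if $u\in U^-nU^-$. Similarly, if $ws_i<w$ then $(t,p)\mapsto x_\ib(t)p$ is injective and $x_\ib(t)p$ has type $ws_i$.
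\end{lem}

\begin{proof}
Put $B=T\hat U^-$, and suppose $s_iw<w$. Then $w^{-1}$ conjugates $x_i^-$ into $U^+$, so $n\hat U^-n(p)U^+\subset\hat U^-n\,n(p)U^+$ for $n\in T\dot s_i$. Moreover, for $g\in Bs_iwU^+$ exactly one coset $uB\subset Bs_iB$ satisfies $u^{-1}g\in BwU^+$, by \eqref{eq:flip}. Induction on $\len(v)$ gives the same two statements for $v$, and $U^+\cap B=1$. Exchanging $0$ and $\infty$ replaces $n(p)$ by $n(p)^{-1}$, which gives the last claim.
\end{proof}

\subsection{Geometric crystals}
Fix nodes $k_1,\dots,k_m$ of $\g$. Put $\psi_j=1+o_{k_j}c_jz$. Let $z_j$ be the zero of $\psi_j$ and $\OO_j$ the local ring at $z_j$. The set $G(\Bbbk(z))/LG$ is the restricted product of the affine Grassmannians at all points of $\Bbbk^\times$. In the one at $z_j$, let $[\lambda]_j$ be the class of $\psi_j^\lambda$, and put
$$
\Gr_j=G(\OO_j)[\varpi_{k_j}^\vee]_j,\qquad \Gr_j^*=G(\OO_j)[-\varpi_{k_j}^\vee]_j .
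$$
These are affine space bundles over flag varieties of Picard rank one. The products $\Gr=\prod_j\Gr_j$ and $\Gr^*=\prod_j\Gr_j^*$ have dimension $N=\sum_j\len(w_{\varpi_{k_j}^\vee})$.

For $\sigma\in W$ put $\lambda_j=\sigma\varpi_{k_j}^\vee$ and $\lambda=\lambda_1+\lambda'=\sum_j\lambda_j$. Lengths of translations add inside a chamber, so we have a reduced factorization
\begin{equation}\label{eq:factor}
w_\lambda=(\tau_{k_1}w_{\lambda'}\tau_{k_1}^{-1})\,w_{\lambda_1}.
\end{equation}
Together with Lemma \ref{lem:sign} this gives $\dot w_\lambda\prod_j(o_{k_j}z)^{\lambda_j}=\dot\tau_{k_1}\cdots\dot\tau_{k_m}$. We denote this element by $\dot\tau$ and its class by $\tau$.

\begin{definition}
Let $X\subset\Gr$ and $X_j\subset\Gr_j$ be the sets of generic points. For $p\in X$ write $g(p)=\dot\tau\,h\,g_-$ with $h\in T$ and $g_-\in\hat U^-$. For $i\in I$ let $\chi_i(p)$ be the $x_i$-coordinate of $g(p)\in\hat U^+$, let $\ve_i(p)$ be the $x_i^-$-coordinate of $g_-$, and let $\gamma_i(p)=\alpha_i(h)$.
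\end{definition}

Here the coordinates are the usual additive characters of $\hat U^\pm$. Since the big cell is open, $X$ is open and the Taylor coefficients of $g(p)$ are regular functions on $X$. They separate points.

\begin{lem}\label{lem:pass}
Let $p\in X$ and $i\ne i'$.
\begin{enumerate}
\item If $\gamma_i+u\ve_i\ne0$, then $x_{\tau(i)}(u)p$ is generic and
\begin{equation}\label{eq:pass}
x_{\tau(i)}(u)\,g(p)=g(x_{\tau(i)}(u)p)\,x_i(u'),\qquad u'=\frac{u}{\gamma_i+u\ve_i}.
\end{equation}
The value of $\ve_{i'}$ at this point is a polynomial in $u'$ of degree at most $-a_{ii'}$.
\item If $1+u\chi_i\ne0$, then $x_i^-(u)p$ is generic. The value of $\chi_{i'}$ at this point is a polynomial in $u$ of degree at most $-a_{ii'}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $g_-=x_i^-(\ve_i)g'$. Then $g'$ lies in the kernel of the $x_i^-$-coordinate, which is normalized by $x_i$. We have $x_{\tau(i)}(u)\dot\tau h=\dot\tau h\,x_i(u/\gamma_i)$ and $x_i(u/\gamma_i)x_i^-(\ve_i)\in T\,x_i^-(\Bbbk)\,x_i(u')$. This gives \eqref{eq:pass}. The new value of $\ve_{i'}$ is the $x_{i'}^-$-coordinate of $x_i(u')g'x_i(-u')$. Its degree is at most $-a_{ii'}$, since $\alpha_{i'}+r\alpha_i$ is not a root for larger $r$. For (2), write $g(p)=g'x_i(\chi_i)$ and argue in the same way.
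\end{proof}

Thus $X$ carries the operators $p\mapsto x_{\tau(i)}((a-1)\gamma_i/\ve_i)\,p$ of Berenstein and Kazhdan \cite{BK}, and we refer to it as a geometric crystal.

\subsection{Definition of the geometric $R$-matrix}
Suppose that $p$ is generic and that $p$ and $p'$ have disjoint supports. Put $p*p'=g(p)p'$. This point agrees with $p$ on the support of $p$, so $*$ is injective. By \eqref{eq:rep} we have $n(p*p')=n(p)n(p')$, and $g(p*p')=g(p)g(p')$ if $p'$ is generic too. Hence every ordering of the factors gives an open embedding such as
$$
X_1\times\cdots\times X_m\to X,\qquad(p_1,\dots,p_m)\mapsto p_1*\cdots*p_m.
$$
The {\it geometric $R$-matrix} is the birational map $R\colon X_1\times X_2\to X_2\times X_1$, $(p_1,p_2)\mapsto(p_2',p_1')$, determined by
$$
g(p_1)\,g(p_2)=g(p_2')\,g(p_1').
$$

\subsection{$\tau$-functions}
Let $V_k$ be the irreducible $G$-module with highest weight $\varpi_k$. For $\lambda=\sigma\varpi_k^\vee$ let $v_\lambda\in V_k$ be the extremal vector of weight $\sigma\varpi_k$, and let $v_\lambda^*\in V_k^*$ be the dual vector. Taking $\lambda=\varpi_{k_j}^\vee$, define $\Bbbk^\times$-bundles over $\Gr_j$ and $\Gr_j^*$ by
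$$
\tGr_j=G(\OO_j)\cdot([\lambda]_j,\Bbbk^\times v_\lambda^*),\qquad
\tGr_j^*=G(\OO_j)\cdot([-\lambda]_j,\Bbbk^\times v_\lambda).
$$
Loops act on vectors by evaluation at $z_j$. We will often use the following fact, valid for all $\lambda\in W\varpi_{k_j}^\vee$:
\begin{equation}\label{eq:fix}
\text{if $\langle\alpha,\lambda\rangle\le0$, then the root subgroup $x_\alpha(\OO_j)$ fixes $([\lambda]_j,v_\lambda^*)$.}
\end{equation}
Let $\tGr$ and $\tGr^*$ be the products of these bundles, and let $\tX\subset\tGr$ be the preimage of $X$. The product $p*p'$ lifts to the bundles: we keep the covectors of $p$ and apply $g(p)$ to those of $p'$.

Let $(p,\eta_1,\dots,\eta_m)\in\tX$. Write $g(p)=a\psi_j^\lambda b$ with $a,b\in G(\OO_j)$. The leading coefficient of $g(p)^{-1}$ on $V_{k_j}$, expanded in powers of $\psi_j$, is $b^{-1}v_\lambda\otimes av_\lambda^*$. So it equals $v_j\otimes\eta_j$ for a unique vector $v_j$. The morphism
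$$
\inv\colon\tX\to\tGr^*,\qquad(p,\eta_1,\dots,\eta_m)\mapsto(g(p)^{-1}LG,v_1,\dots,v_m)
$$
is injective, hence an open embedding. We use $\tGr$ to parametrize $\tX$, and $\tGr^*$ as a partial compactification. The {\it degree} $\bl=(\ell_1,\dots,\ell_m)$ of a homogeneous function is its degree in $v_1,\dots,v_m$.

\section{Cluster $R$-matrix}\label{sec:clR}

\subsection{Word charts and product charts}\label{ssec:charts}
A {\it family} is a torus mapping injectively into $\tGr$ (for some set of factors), all of whose points have the same type. It comes with a group of monomials $M$, a form $\omega$, and weights such that $f(hp)=h^{\wt f}f(p)$ for $f\in M$ and $h\in T$. There is one coordinate $\Delta_j$ for each factor, and the other coordinates have degree zero. The monomials of degree zero form a subgroup $M^\circ$. We lift their weights to $Q$, with $\wt c_j=\delta$. We use three constructions.

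\begin{enumerate}
\item[(F1)] For $\sigma\in W$ and $\lambda_j=\sigma\varpi_{k_j}^\vee$, the family $Z_\sigma$ consists of the points $([\lambda_j]_j,\Delta_j^{-1}v_{\lambda_j}^*)_j$. Its type is $z^\lambda$, where $\lambda=\sum\lambda_j$. We have $\wt\Delta_j=\sigma\varpi_{k_j}$. We set $\omega(c_j,\Delta_j)=2d_{k_j}$, and all other pairs of generators are orthogonal.

\item[(F2)] Let $Z$ have type $w$. If $s_iw<w$, the family $x_iZ$ consists of the points $x_i(t)p$ with $p\in Z$. If $ws_i<w$, the family $x_\ib Z$ consists of the points $x_\ib(t)p$. In both cases $\wt t=\alpha_i$. For a monomial $f$ of $Z$ we set $\omega(t,f)=(\alpha_i,\wt f)$ in the first case and $\omega(t,f)=-(\alpha_i,\wt f)$ in the second.

\item[(F3)] If $Z$ is generic and $Z'$ involves other factors, the family $Z*Z'$ consists of the points $p*p'$. For monomials $f$ of $Z$ and $f'$ of $Z'$, of degrees $\bl$ and $\bl'$, we set
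$$
\omega(f,f')=(\wt f,\wt f')-\sum_{j,j'}\ell_j\ell'_{j'}(\varpi_{k_j},\varpi_{k_{j'}}).
$$
\end{enumerate}

Construction (F2) is justified by Lemma \ref{lem:type}. A generic family of dimension $N+m$ is a chart on $\tX$. A {\it word chart} is a family $x_\bi Z_\sigma=x_{i_1}\cdots x_{i_N}Z_\sigma$, where $\bi$ is a reduced word for $w_\lambda$. Its coordinates are $t_1,\dots,t_N,\Delta_1,\dots,\Delta_m$. A {\it product chart} is a $*$-product of word charts of the single factors, taken in any order.

\begin{lem}\label{lem:moment}
In a word chart $\gamma_i$ is a monomial, in which $c_j$ has exponent $\langle\alpha_i,\lambda_j\rangle$. We have
\begin{equation}\label{eq:moment}
\wt\gamma_i=\alpha_{\tau(i)}-\alpha_i,\qquad\omega(\gamma_i,f)=(\alpha_i+\alpha_{\tau(i)},\wt f)\quad\text{for }f\in M.
\end{equation}
\end{lem}

\begin{proof}
Let $p_r$ be the point of $x_{i_r}\cdots x_{i_N}Z_\sigma$ and $w_r$ its type. By Lemma \ref{lem:type} and \eqref{eq:flip},
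$$
n(p_r)=h_r\,\dot s_{i_r}\cdots\dot s_{i_N}\prod_j(o_{k_j}z)^{\lambda_j},\qquad
h_{N+1}=\prod_jc_j^{\lambda_j},\quad h_r=\alpha_{i_r}^\vee(t_r)\,s_{i_r}(h_{r+1}).
$$
We claim that for $\beta\in Q$ and $f$ free of $t_1,\dots,t_{r-1}$,
$$
\wt h_r^\beta=\beta-w_r^{-1}\beta,\qquad\omega(h_r^\beta,f)=(\beta+w_r^{-1}\beta,\wt f).
$$
For $r=N+1$ this follows from $(\beta,\sigma\varpi_k)=d_k\langle\beta,\sigma\varpi_k^\vee\rangle$. For the inductive step use $h_r^\beta=t_r^{\langle\beta,\alpha^\vee\rangle}h_{r+1}^{s\beta}$, where $\alpha=\alpha_{i_r}$ and $s=s_{i_r}$. The first formula follows at once, and so does the second for $f$ free of $t_r$. For $f=t_r$ we get $-(\alpha,s\beta-w_r^{-1}\beta)=(\alpha,\beta+w_r^{-1}\beta)$. Now take $r=1$ and $\beta=\alpha_{\tau(i)}$.
\end{proof}

\begin{lem}\label{lem:g}
Let $m=1$. In a word chart we have $g(p)=x_\bi(\mathbf t)\,\psi_1^\lambda\,u$, where $u\in U^+$ takes values in $\sigma N^-\sigma^{-1}$, depends polynomially on $c_1$, and equals $1$ at $c_1=0$. In particular,
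\begin{equation}\label{eq:feigin}
\chi_i=\sum_{r:\,i_r=i}t_r+(\text{terms of positive degree in }c_1).
\end{equation}
\end{lem}

\begin{proof}
Let $V$ be the group of loops in $LG$ with values in $\sigma N^-\sigma^{-1}$. Write $x_\bi(\mathbf t)=v\,n\,v'$ with $v\in U^-$, $n\in T\dot w_\lambda$ and $v'\in U^-\cap w_\lambda^{-1}U^+w_\lambda\subset V$. The loop $\psi_1^{-\lambda}v'\psi_1^\lambda$ lies in $V$ and is polynomial in $c_1$. Since $V$ is nilpotent, this loop factors as $v''u^{-1}$, with $v''\in V\cap U^-$ and $u\in V\cap U^+$ polynomial in $c_1$. At $c_1=0$ we get $u=1$. Now $x_\bi(\mathbf t)\psi_1^\lambda u=v\,n\,\psi_1^\lambda v''$. The left side lies in $\hat U^+$. The right side lies in $\hat U^-n\,(o_{k_1}c_1z)^\lambda$, because the latter element of $\NN$ has length zero.
\end{proof}

An {\it $i$-chart} is a word chart whose first letter is $\tau(i)$. Such a word exists exactly when $\langle\alpha_i,\lambda\rangle<0$. So there is an $i$-chart for every $i\in I$.

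\begin{lem}\label{lem:first}
Let $t$ denote the first coordinate of a chart.
\begin{enumerate}
\item In an $i$-chart, $\gamma_i/t^2$ is independent of $t$ and $\ve_i=\gamma_i/t$. For $i'\neq i$, the function $\ve_{i'}$ is a polynomial in $1/t$ of degree at most $-a_{ii'}$. For all $i'$,
\begin{equation}\label{eq:chi}
\chi_{i'}=\delta_{i',\tau(i)}\,t+\delta_{i',i}\,\ve_i^{-1}+(\text{terms independent of }t).
\end{equation}
\item In an $i$-chart, the divisor $t=\infty$ is a prime divisor $D_i$ of $\tGr^*$ outside $\tX$. These divisors are distinct for distinct $i$.
\item In a chart $x_\ib Z$ we have $\chi_i=t$. For $i'\ne i$, the function $\chi_{i'}$ is a polynomial in $1/t$ of degree at most $-a_{ii'}$.
\end{enumerate}
\end{lem}

\begin{proof}
The exponent of $t$ in $\gamma_i$ is $2$ by the proof of Lemma \ref{lem:moment}. The action of $x_{\tau(i)}(u)$ replaces $t$ by $t+u$, and the point with $t=0$ is not generic. So $\gamma_i=t\ve_i$ by Lemma \ref{lem:pass}(1). It follows that $u'=\ve_i(t)^{-1}-\ve_i(t+u)^{-1}$ in \eqref{eq:pass}. This gives the rest of (1). In the same way (3) follows from Lemma \ref{lem:pass}(2).

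By \eqref{eq:pass}, the map $\inv$ turns translation of $\ve_i^{-1}$ by $-u'$ into the action of $x_i(u')$. Hence $\inv$ extends over $1/t=0$. The extension is injective, since any two points can be translated simultaneously into the torus. So it is an open embedding. The function $\ve_i$ has a pole along the added divisor, while the other $\ve_{i'}$ do not. This proves (2).
\end{proof}

\subsection{The geometric $R$-matrix as a sequence of mutations}
We call two charts on $\tX$ {\it equivalent} if they are related by mutations at directions in $M^\circ$ of weight $0\in Q$, and by multiplying the $\Delta_j$ by constants.

\begin{thm}\label{thm:equiv}
All word charts and all product charts are equivalent. In particular, the geometric $R$-matrix is a sequence of mutations for every pair of nodes. For each $i\in I$, these charts are also equivalent to a chart of the form $x_\ib Z$.
\end{thm}

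\begin{thm}\label{thm:seed}
The seed of each of these charts consists of $N+m-|I|$ multiplicatively independent monomials of weight zero in $M^\circ$. The prime divisors of $\tGr^*$ which miss the chart are the $\nu_y$, for $y$ in the seed, and the $D_i$, for $i\in I$.
\end{thm}

See \S\ref{ssec:moves}--\S\ref{ssec:seedproof} for the proofs. We fix the atlas of one word chart, and rescale the $\Delta_j$ in the other charts so that they belong to it. Theorem \ref{thm:seed} says that $\Bbbk[\tX]$ is the upper cluster algebra of this atlas. Its frozen variables vanish on the $D_i$, and $\Bbbk[\tGr^*]$ is the version in which they are not inverted. The functions $\chi_i$, $\ve_i$ and $\gamma_i^{\pm1}$ are cluster monomials.

\begin{example}\label{ex:ILP}
Let $G=GL_n$ with $n\ge3$, and let all $k_j=1$. Then $o_1=(-1)^{n-1}$ and $w_{\varpi_1^\vee}=s_{n-1}\cdots s_1$. A point of $X_j$ is a loop $1+\sum_{i\in I}t_{j,i}e_i$ with $\prod_it_{j,i}=c_j$, where the $e_i$ are the Chevalley generators. The form is
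$$
\omega(t_{j,i},t_{j,i+1})=1,\qquad\omega(t_{j,i},t_{j',i'})=a_{ii'}\quad\text{for }j<j'.
$$
Setting $t_{j,i}=q_{j,i-j+1}$ and $q=\epsilon^{-1}$ we recover the geometric $R$-matrix and the quantum torus of \cite[\S4, \S5]{ILP}. The function $\chi_i=\sum_jt_{j,i}$ is the first loop elementary symmetric function. The seed has $n(m-1)$ elements, as many as there are vertices on the inner cycles of the quiver $Q_{n,m}$ of \cite{ILP}.

For two copies of the trivalent node of $E_8$ we have $N=540$, and the seed has $533$ elements.
\end{example}

\section{Quantum geometric $R$-matrix}\label{sec:quant}

\subsection{Yang--Baxter relation}
Let $\tF$ be the skew field of our atlas, and let $\FF\subset\tF$ be generated by the monomials of degree zero. Let $\FF_j\subset\tF_j$ be the same objects for the $j$-th factor alone. An element has weight $\beta$ if it is a quotient of Laurent polynomials of weights $\beta+\beta'$ and $\beta'$. This notion does not depend on the chart.

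Let $\FF_1\otimes\cdots\otimes\FF_m$ denote the skew field of fractions of the twisted tensor product, in which
$$
f\,f'=q^{(\wt f,\wt f')}f'f\qquad\text{for }f\in\FF_j,\ f'\in\FF_{j'},\ j<j'.
$$
A product chart identifies it with $\FF$, for any order of the factors. For $m=2$ we define the {\it quantum geometric $R$-matrix} as the composite
$$
R^q\colon\FF_2\otimes\FF_1\xrightarrow{\ \sim\ }\FF\xrightarrow{\ \sim\ }\FF_1\otimes\FF_2 .
$$
It is a sequence of quantum mutations, and its classical limit is the pullback by $R$. For general $m$ let $R_j^q$ act by $R^q$ on the factors in positions $j$ and $j+1$, and fix the others.

\begin{thm}\label{thm:YB}
For all nodes $k_1,\dots,k_m$, the $R_j^q$ are isomorphisms of skew fields. They satisfy $R_j^qR_{j+1}^qR_j^q=R_{j+1}^qR_j^qR_{j+1}^q$ and $R_j^qR_j^q={\rm id}$, and $R^q_j$ commutes with $R_{j'}^q$ for $|j-j'|>1$.
\end{thm}

\begin{proof}
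A direction of weight zero in two adjacent factors is orthogonal to the coordinates of the other factors. So $R_j^q$ is a sequence of quantum mutations between two product charts of $\tX$. By Theorem \ref{thm:known}(1), it is the composite of the two identifications with $\FF$. The relations follow.
\end{proof}

\begin{cor}\label{cor:inv}
Let $k_1=\cdots=k_m$, so that the $R_j^q$ followed by relabelling generate an action of $\mS_m$ on $\FF$. In a word chart this action fixes $[t_1],\dots,[t_N]$ and permutes the central elements $c_j$. Hence $\FF^{\mS_m}$ is the skew field of the quantum torus generated by the $[t_r]$ and the elementary symmetric functions of the $c_j$.
\end{cor}

\begin{proof}
Relabelling the factors takes a word chart to itself.
\end{proof}

\subsection{Quantum geometric crystals}
Using Lemma \ref{lem:newton}, define elements of $\FF$ by
$$
E_i=[\chi_i],\qquad F_i=[\ve_i],\qquad\Gamma_i=[\gamma_i].
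$$
They do not depend on an ordering of the factors, so they are invariant under the $R^q_j$. The weights of $E_i$ and $F_i$ are $\alpha_i$ and $-\alpha_i$.

\begin{thm}\label{thm:rel}
The $E_i$ satisfy the quantum Serre relations of $\hat\g$, and so do the $F_i$. For $f\in\tF$ of weight $\beta$, and $a=(\alpha_i,\alpha_{i'})$, we have
\begin{align}
\Gamma_if&=q^{(\alpha_i+\alpha_{\tau(i)},\beta)}f\,\Gamma_i,\label{eq:Gamma}\\
q^{a/2}E_{i'}F_i-q^{-a/2}F_iE_{i'}&=(q_i-q_i^{-1})(\delta_{i',i}-\delta_{i',\tau(i)}\Gamma_i).\label{eq:EF}
\end{align}
\end{thm}

\begin{proof}
Equation \eqref{eq:Gamma} is \eqref{eq:moment}. Work in an $i$-chart with first coordinate $t$. For a monomial $f$ of degree $-r$ in $t$, (F2) and \eqref{eq:moment} give
\begin{equation}\label{eq:order}
\omega(t,f)=(\alpha_{\tau(i)},\wt f)+2d_ir,\qquad\omega(\ve_i,f)=(\alpha_i,\wt f)-2d_ir.
\end{equation}
If $\wt f=\alpha_{i'}$, it follows that
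$$
q^{a/2}[f]F_i-q^{-a/2}F_i[f]=(q_i^r-q_i^{-r})[\ve_if].
$$
By \eqref{eq:chi} and Lemma \ref{lem:newton}, $E_{i'}$ equals $\delta_{i',\tau(i)}[t]+\delta_{i',i}[\ve_i^{-1}]$ plus terms with $r=0$. This proves \eqref{eq:EF}.

Let $i'\ne i$. By Lemmas \ref{lem:first}(1) and \ref{lem:newton}, each term $[f]$ of $F_{i'}$ has $0\le r\le-a_{ii'}$. By \eqref{eq:order} it satisfies $F_i[f]=q_i^n[f]F_i$ for some $n\in\{a_{ii'},a_{ii'}+2,\dots,-a_{ii'}\}$. So $F_{i'}$ is killed by the product, over these $n$, of the operators $f\mapsto F_if-q_i^nfF_i$. By the $q$-binomial theorem this is the Serre relation. For the $E_i$ we argue in the same way in a chart $x_\ib Z$, using Lemma \ref{lem:first}(3).
\end{proof}

For $f\in\tF$ of weight $\beta$ put $b=(\alpha_i,\beta)$, and define
$$
\be_if=\frac{q^{-b/2}E_if-q^{b/2}fE_i}{q_i-q_i^{-1}},\qquad
\bff_if=\frac{q^{b/2}fF_i-q^{-b/2}F_if}{q_i-q_i^{-1}},\qquad K_if=q^bf.
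$$

\begin{cor}\label{cor:action}
These operators define an action of $\Uq$ on the span of the weight vectors in $\tF$. Multiplication is a module map for the coproduct $x\mapsto x\otimes K_i^{-1/2}+K_i^{1/2}\otimes x$, where $x=\be_i$ or $\bff_i$.
\end{cor}

\begin{proof}
Let $C$ be either side of \eqref{eq:EF} and let $b'=(\alpha_{i'},\beta)$. Expanding the definitions gives
$$
(q_i-q_i^{-1})(q_{i'}-q_{i'}^{-1})\,[\be_{i'},\bff_i]f=q^{(b+b')/2}fC-q^{-(b+b')/2}Cf.
$$
The term $\Gamma_i$ cancels by \eqref{eq:Gamma}, and we get $[\be_{i'},\bff_i]=\delta_{i',i}(K_i-K_i^{-1})/(q_i-q_i^{-1})$.

Write $\be_i=A_i+B_i$, where $A_i$ is the term with $E_i$ on the left. The $A_i$ satisfy the Serre relations, as do the $B_i$, and $B_{i'}A_i=q^{(\alpha_i,\alpha_{i'})}A_iB_{i'}$. Hence the sums satisfy the Serre relations; this is the statement that the coproduct of $\Uq$ is well defined. The same applies to the $\bff_i$. The last claim is immediate from the definitions.
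\end{proof}

A product chart in which the $j$-th factor comes last gives an embedding $\iota_j\colon\tF_j\to\tF$. In terms of a fixed ordering, $\iota_j$ is obtained by applying quantum geometric $R$-matrices to the last factor.

\begin{lem}\label{lem:iota}
The map $\iota_j$ commutes with the action of $\Uq$.
\end{lem}

\begin{proof}
Write a point as $p'*p$ with $p\in X_j$, and put $i^+=\tau_{k_j}(i)$. From $g(p'*p)=g(p')g(p)$ we get
$$
\chi_i=\chi_i(p)+\chi_i(p'),\qquad\ve_i=\ve_i(p)+\gamma_i(p)\,\ve_{i^+}(p').
$$
For each of the two formulas, choose charts for $p$ and $p'$ in which both summands are monomials. The product of these charts belongs to the atlas. The ratio of the summands is primitive, because it has degree $\pm1$ in the first coordinate of $p$. By Lemma \ref{lem:newton} the formula therefore holds for $E_i$ or $F_i$, with each summand in brackets. By (F3) and \eqref{eq:moment}, the second summand $g$ satisfies $\omega(g,f)=(\alpha_i,\wt f)$ for all monomials $f$ of the last factor. So it contributes nothing to $\be_if$ or $\bff_if$.
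\end{proof}

\begin{remark}
The crystal operator of Berenstein and Kazhdan multiplies the first coordinate of an $i$-chart by a parameter. When this parameter is $q_i^{2n}$, by \eqref{eq:order} its quantization is the automorphism $f\mapsto q^{-n(\alpha_i,\wt f)}F_i^nfF_i^{-n}$. These operators therefore commute with the quantum geometric $R$-matrices. Conjugation by powers of Chevalley generators was used in this way by Kuroki \cite{Kur}.
\end{remark}

\begin{remark}
Suppose that $\tau$ acts trivially on $I$. After adjoining $[\gamma_i^{1/2}]$, Theorem \ref{thm:rel} says that $E_i/(q_i-q_i^{-1})$, $[\gamma_i^{-1/2}]F_i/(1-q_i^2)$ and $[\gamma_i^{1/2}]$ satisfy the relations of the generators $e_i,f_i,K_i$. So we get a homomorphism from $\Uq$ to a quantum torus for each chart, and these homomorphisms are intertwined by mutations.
\end{remark}

\section{Kirillov--Reshetikhin modules}\label{sec:KR}

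\subsection{From the quantum geometric $R$-matrix to the quantum $R$-matrix}
Put $\KK=\QQ(q^{1/D})(c_1,\dots,c_m)\subset\tF$. This field is normalized by every monomial. The operators $\be_i$ and $\bff_i$ are linear for left multiplication by $\KK$.

\begin{definition}
The {\it quantum upper cluster algebra} $\A=\bigoplus_{\bl\in\Z^m}\A_\bl$ consists of the elements of $\tF$ which lie in $\KK\,\TT_\theta$ for every chart $\theta$ of the atlas, and which contain no positive power of the first coordinate in any word chart. We write $\A^{(j)}$ for the same algebra for the $j$-th factor alone.
\end{definition}

Recall that $W^{k,\ell}(a)$ is the simple module whose only nontrivial Drinfeld polynomial is $P_k(u)=\prod_{r=0}^{\ell-1}(1-aq_k^{2r}u)$.

\begin{thm}\label{thm:KR}
The algebra $\A$ is stable under $\Uq$, and its classical limit spans $\Bbbk[\tGr^*]$. We have $\A_\bl=0$ unless all $\ell_j\ge0$. Moreover:
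\begin{enumerate}
\item For $\ell\ge0$ we have $\A^{(j)}_\ell\cong W^{k_j,\ell}(\kappa\,c_j)$, where $\kappa\in\QQ(q^{1/D})^\times$ depends only on $k_j$ and $\ell$. The highest weight vector is the monomial $[\Delta_j^\ell]$ of a word chart with $\sigma=1$.
\item For every ordering of the factors, the map
$$
f_1\otimes\cdots\otimes f_m\mapsto\iota_1(f_1)\cdots\iota_m(f_m)
$$
is an isomorphism of $\Uq$-modules from $\A^{(1)}_{\ell_1}\otimes\cdots\otimes\A^{(m)}_{\ell_m}$, with scalars extended to $\KK$, onto $\A_\bl$.
\end{enumerate}
\end{thm}

A tensor product of KR modules with independent spectral parameters is simple \cite{Cha}. So its $R$-matrix is, up to a scalar, the only isomorphism to the opposite product. We obtain the following.

\begin{cor}\label{cor:R}
Let $m=2$, so that $\iota_2(w)=1\otimes w$ and $\iota_1(v)=R^q(1\otimes v)$. For $v\in\A^{(1)}_{\ell_1}$ and $w\in\A^{(2)}_{\ell_2}$, there is a unique tensor $\sum_sw_s\otimes v_s$ such that
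$$
R^q(1\otimes v)\cdot(1\otimes w)=\sum_s(1\otimes w_s)\cdot R^q(1\otimes v_s).
$$
The map $v\otimes w\mapsto\sum_sw_s\otimes v_s$ is the quantum $R$-matrix of $W^{k_1,\ell_1}$ and $W^{k_2,\ell_2}$, up to a scalar.
\end{cor}

Here $R^q$ is extended to the $\tau$-functions by the same sequence of mutations.

\begin{example}
Let $G=GL_2$ and $m=2$. A product chart has coordinates $t_1,\Delta_1,t_2,\Delta_2$, with
\begin{gather*}
\omega(t_1,t_2)=\omega(c_1,\Delta_1)=\omega(c_2,\Delta_2)=2,\\
\omega(t_1,\Delta_1)=\omega(t_2,\Delta_2)=\omega(t_1,\Delta_2)=\omega(\Delta_1,t_2)=1,
\end{gather*}
and all other pairs orthogonal. Put $x=c_2/c_1$. Then $F_1=[1/t_2]+[xt_1/t_2^2]$. The two modules of level one have bases $\xi_j$ and $\eta_j=\bff_1\xi_j$, where
\begin{align*}
\xi_1&=[\Delta_1]+[\Delta_1t_2/t_1],&\eta_1&=[\Delta_1/t_1]+[x\Delta_1/t_2],\\
\xi_2&=[\Delta_2],&\eta_2&=[\Delta_2/t_2].
\end{align*}
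We have $\xi_1\xi_2=\xi_2\xi_1$. With $A=[\Delta_1\Delta_2/t_1]$ and $B=[\Delta_1\Delta_2/t_2]$,
$$
\xi_1\eta_2=q^{1/2}A+q^{-1/2}B,\quad\eta_2\xi_1=q^{-1/2}A+q^{1/2}B,\quad\xi_2\eta_1=q^{1/2}A+q^{-1/2}xB.
$$
Eliminating $A$ and $B$ gives the weights of the six-vertex model:
$$
\xi_1\eta_2=\frac{q^2-1}{q^2-x}\,\xi_2\eta_1+\frac{q(1-x)}{q^2-x}\,\eta_2\xi_1 .
$$
\end{example}

The rest of this section is devoted to the proof of Theorem \ref{thm:KR}. The idea is to bound $\A$ from above by its classical limit, and from below by a simple module.

\subsection{Classical sections}
Let $k=k_j$, and let $H_{k,\ell}$ be the space of regular functions of degree $\ell$ on $\tGr_j^*$. The functions of degree $\bl$ on $\tGr^*$ form the space $H_\bl=\bigotimes_jH_{k_j,\ell_j}$.

\begin{lem}\label{lem:H}
The weights of $H_{k,\ell}$ are at most $\ell\varpi_k$. The weights $\ell\varpi_k$ and $\ell\varpi_k-\alpha_k$ have multiplicity at most one. We have $H_{k,\ell}=0$ for $\ell<0$, and $\dim H_{k,\ell}\le\dim W^{k,\ell}(a)$ for $\ell\ge0$.
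\end{lem}

\begin{proof}
Put $\lambda=\varpi_k^\vee$. The orbit $N^-(\OO_j)[-\lambda]_j$ is an open affine space in $\Gr_j^*$. It has $\langle\alpha,\lambda\rangle$ coordinates of weight $-\alpha$ for each positive root $\alpha$. The function $\langle v_j,v_\lambda^*\rangle$ has weight $\varpi_k$ and trivializes the bundle there. This proves the claims about weights. As $H_{k,\ell}$ is a rational $G$-module, it is finite dimensional, and it is zero for $\ell<0$.

The dual of $H_{k,\ell}$ is a module for the current algebra $\g[\psi_j]$, generated by evaluation at $([-\lambda]_j,v_\lambda)$. This vector has weight $\ell\varpi_k$. It is killed by $\mathfrak n^+[\psi_j]$, by $\psi_j\mathfrak h[\psi_j]$, by $\psi_jf_k$ and by the $f_i$ with $i\ne0,k$, since these fix the point. It is also killed by $f_k^{\ell+1}$. These are the defining relations of the KR module for the current algebra \cite{CM}. By \cite{AK} the dimension of that module is at most the fermionic sum, which equals $\dim W^{k,\ell}(a)$ by \cite{DFK,Her}.
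\end{proof}

\subsection{Proof of Theorem \ref{thm:KR}}
{\it Stability.} The $E_i$ and $F_i$ are Laurent polynomials in every chart. In an $i$-chart, the only terms of the $E_{i'}$ and $F_{i'}$ with positive degree in $t$ are $[t]$ in $E_{\tau(i)}$ and $[\ve_i]=F_i$. Both have degree one. By \eqref{eq:order} they contribute nothing to $\be_{\tau(i)}f$ and $\bff_if$ when $f$ has degree zero in $t$. So $\A$ is stable.

{\it Upper bound.} The classical limit of an element of $\A_\bl$ is a Laurent polynomial in every chart and has no pole along any $D_i$. By Theorem \ref{thm:seed} it lies in $H_\bl$. A finite dimensional $\KK$-subspace of a quantum torus has a basis whose classical limits are linearly independent. Hence the weight multiplicities of $\A_\bl$ over $\KK$ are at most those of $H_\bl$.

{\it One factor.} Let $m=1$ and $k=k_1$, and take a word chart with $\sigma=1$. Up to our constant rescaling of $\Delta_1$, Lemma \ref{lem:g} gives $v_1=\Delta_1u^{-1}v_\lambda$, with $u$ taking values in $N^-$. So $\Delta_1=\langle v_1,v_\lambda^*\rangle$ is regular on $\tGr^*$. By Lemma \ref{lem:newton}, $[\Delta_1^\ell]\in\A_\ell$.

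By the upper bound and Lemma \ref{lem:H}, $\A_\ell$ is finite dimensional and $[\Delta_1^\ell]$ spans its highest weight space, of weight $\ell\varpi_k$. We use the classification of finite dimensional modules \cite[\S12.2]{CP}. The simple subquotient $L$ with this highest weight has one nontrivial Drinfeld polynomial $P_k$, of degree $\ell$. Decompose its roots into $q_k$-strings in general position. For the subalgebra $U_{q_k}'(\hat{\mathfrak{sl}}_2)$ at the node $k$, the simple module with polynomial $P_k$ is a tensor product with one factor for each string. So the multiplicity of $\ell\varpi_k-\alpha_k$ in $L$ is at least the number of strings. Hence there is at most one string, and $L=W^{k,\ell}(a)$ for some $a\in\KK^\times$. Since
$$
\dim L\le\dim\A_\ell\le\dim H_{k,\ell}\le\dim L,
$$
we have $\A_\ell=L$, and its classical limit spans $H_{k,\ell}$.

Extend the $Q$-grading of $M^\circ$ by giving $\Delta_1$ degree zero. The operators $\be_i$ and $\bff_i$ have degrees $\pm\alpha_i$. For $\ell>0$, the Drinfeld generator $h_{k,1}$ has degree $\delta$ and acts on $[\Delta_1^\ell]$ by a nonzero multiple of $a$. So $a$ has degree $\delta$, that is, $a=\kappa c_1$. This proves (1).

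{\it Several factors.} The $j$-th component of $\inv(p'*p)$, for $p\in\tX_j$, is $\inv(p)$. Hence $\iota_j[\Delta_j^\ell]$ is the quantization of a monomial which is regular on $\tGr^*$, and it lies in $\A$. By (1) and Lemma \ref{lem:iota}, $\iota_j(\A_\ell^{(j)})\subset\A$. By dimension, its classical limit spans the $j$-th tensor factor $H_{k_j,\ell}$. Choose bases of the $\iota_j(\A^{(j)}_{\ell_j})$ with independent classical limits. The classical limits of their products, in any fixed order, form a basis of $H_\bl$. So the multiplication map in (2) is injective, and it is surjective by the upper bound. It is $\KK$-linear because $\iota_j(\tF_j)$ commutes with $c_{j'}$ for $j'\ne j$. It is a module map by Corollary \ref{cor:action}. \qed

\section{Proofs}\label{sec:proof}

\subsection{Proof of Lemma \ref{lem:sign}}\label{ssec:sign}
Let $\tau=\tau_k$, and first take $\lambda=\varpi_k^\vee$. For either sign, conjugation by $\dot w_\lambda(\pm z)^\lambda$ sends $e_i$ to $\kappa_ie_{\tau(i)}$ with $\kappa_i=\pm1$. If $i\ne0,k$, then $z^\lambda$ commutes with $e_i$ and $w_\lambda\alpha_i=\alpha_{\tau(i)}$. So $\kappa_i=1$, by the standard property of the lifts $\dot v$. Changing the sign changes $\kappa_k$, and we choose $o_k$ so that $\kappa_k=1$.

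Write $\delta=\sum a_i\alpha_i$. By Kostant's theorem on cyclic elements \cite{Kos}, some invariant polynomial on $\g$ takes the value $z\prod_iu_i^{a_i}$ on $\sum_{i\in I}u_ie_i$. Its invariance gives $\prod_i\kappa_i^{a_i}=1$, so $\kappa_0=1$.

Now suppose that the lemma holds for $\lambda$, and that $\langle\alpha_i,\lambda\rangle>0$ for some $i\ne0$. Then $w_\lambda=vs_i$ and $w_{s_i\lambda}=s_{\tau(i)}v$ are reduced factorizations. Hence $\dot w_{s_i\lambda}(o_kz)^{s_i\lambda}=\dot s_{\tau(i)}\dot\tau_k\dot s_i^{-1}=\dot\tau_k$. Such steps reach all of $W\varpi_k^\vee$. \qed

\subsection{Local moves}\label{ssec:moves}
A weight zero monomial of degree zero, in the coordinates of a family $Z$, is orthogonal to all coordinates which are added to $Z$ later by (F2) or (F3). So an equivalence between charts of one factor of a $*$-product gives an equivalence between the larger charts. In the same way, each of the following four moves can be applied inside a chart and yields an equivalent chart.

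\smallskip
{\it Braid move.} Consider a braid move of length $2$, $3$, $4$ or $6$ among consecutive unbarred letters, with product $v\in\Waff$. The two words give charts on $U^v$. They are related by mutations, starting from the seed whose elements are the ratios $t_r/t_{r+2}$ \cite[\S3]{FG06}. The intermediate coordinate systems are cluster charts on $U^v$ \cite{BFZ,SW}. By Lemma \ref{lem:type} they give charts on $\tX$. The directions are orthogonal to all coordinates outside the move. For example, the identity
$$
x_i(t)\,x_{i'}(s)\,x_i(t')=x_{i'}\Bigl(\frac{s}{1+y}\Bigr)\,x_i(t'(1+y))\,x_{i'}\Bigl(\frac{sy}{1+y}\Bigr)
$$
for $a_{ii'}=a_{i'i}=-1$ is the mutation at $y=t/t'$.

\smallskip
{\it Swap.} We replace $x_ix_{\bar\imath'}Z$ by $x_{\bar\imath'}x_iZ$. The latter is a family because the length of the type still drops by two. If $i\ne i'$ the letters commute, and $(M,\omega)$ does not change. If $i=i'$ we use \eqref{eq:swap}. By (F2), the direction $y=s/t$ has $y^\vee(s)=y^\vee(t)=1$, and $y^\vee(f)=\langle\wt f,\alpha_i^\vee\rangle$ for monomials $f$ of $Z$. So the new coordinates are $\mu_y(t)$, $\mu_y(s)$ and $\mu_y(f)$. The transported form is the one prescribed by (F2).

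\smallskip
{\it Flip.} Suppose that $x_i^-$ fixes every point of a family $Z$ of type $w$. Suppose also that $\dot s_iZ$, with the transported coordinates and form, is a family of type $s_iws_i$ with $\len(s_iws_i)=\len(w)$. By \eqref{eq:flip} we may replace $x_iZ$ by $x_\ib(\dot s_iZ)$. The coordinate $t$ is kept, and a monomial $f$ of $Z$ of weight $\beta$ is replaced by $f'=t^{-\langle\beta,\alpha_i^\vee\rangle}f$, of weight $s_i\beta$. We have
$$
\omega(t,f')=(\alpha_i,\beta)=-(\alpha_i,s_i\beta),\qquad\omega(f_1',f_2')=\omega(f_1,f_2).
$$
So $(M,\omega)$ does not change.

\smallskip
{\it Passing move.} Let $Z$ be an $i$-chart of a single factor, of type $\tau$, with first coordinate $t$. Let $Z'$ be a family for which $x_iZ'$ is defined. We replace $x_{\tau(i)}(Z*Z')$ by $Z*(x_iZ')$. Let $u$ be the coordinate of the letter $\tau(i)$ being moved, and put $y=u/t$. By \eqref{eq:pass} and Lemma \ref{lem:first}(1), the coordinates $t$ and $u$ are replaced by
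$$
t+u=t(1+y),\qquad u'=u\gamma_i^{-1}(1+y)^{-1},
$$
and the others are unchanged. We have $y^\vee(t)=y^\vee(u)=1$, and $y^\vee$ vanishes on the other coordinates. So the new coordinates are $\mu_y(t)$ and $\mu_y(u/\gamma_i)$. By \eqref{eq:moment} the weight of $u/\gamma_i$ is $\alpha_i$, and for a monomial $f$ of $Z$,
$$
\omega(f,u/\gamma_i)=-(\alpha_{\tau(i)},\wt f)+(\alpha_i+\alpha_{\tau(i)},\wt f)=(\wt f,\alpha_i).
$$
Its pairing with the remaining coordinates is determined by its weight. So the transported form is the one prescribed by (F2) and (F3).

\subsection{Proof of Theorem \ref{thm:equiv} for one factor}\label{ssec:one}
Let $m=1$, and write $k,c,\psi,\Delta$ without the index. By braid moves, all word charts with the same $\lambda\in W\varpi_k^\vee$ are equivalent. The group $W$ is generated by $s_k$ and the stabilizer of $\varpi_k^\vee$. So it is enough to compare
$$
\lambda=\sigma\varpi_k^\vee\quad\text{and}\quad\lambda'=\lambda-\alpha^\vee,\qquad\text{where }\alpha=\sigma\alpha_k.
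$$
These span an edge of the convex hull of $W\varpi_k^\vee$. We will transform both word charts into a chart built on the curve joining $[\lambda]$ to $[\lambda']$.

Since $\langle\alpha,\lambda\rangle=1$, the element $w_\lambda$ has exactly one inversion $\beta$ in $\alpha+\Z\delta$. The corresponding inversion of $w_{\lambda'}$ is $\beta'=\delta-\beta$. Write a reduced word for $w_\lambda$ as $(\mathbf a,i,\mathbf b)$, where $\mathbf a$ and $\mathbf b$ are words for elements $a$ and $b$ with $\beta=b^{-1}\alpha_i$. Put $x_\beta(s)=\dot b^{-1}x_i(s)\dot b$. Let $C$ consist of the points $x_\beta(s)p$ with $p\in Z_\sigma$ and $s\neq0$. We set $\wt s=\beta$, $\omega(s,\Delta)=d_k$ and $\omega(s,c)=0$.

\begin{lem}\label{lem:edge}
The torus $C$ is a family of type $s_\beta z^\lambda$, which has length $N-1$. The word $(\mathbf a,\mathbf b)$ is reduced, and for $p\in C$,
\begin{equation}\label{eq:edge}
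\dot a\,\dot b\,n(p)=\dot\tau\,c^\lambda\,\alpha^\vee(s)^{-1}.
\end{equation}
\end{lem}

\begin{proof}
Put $\zeta=o_kcz$. In $GL_2$ we have
$$
\begin{pmatrix}1&s\\0&1\end{pmatrix}
\begin{pmatrix}1+\zeta&0\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-\zeta/s&1\end{pmatrix}
=\begin{pmatrix}1&-s/\zeta\\1/s&1\end{pmatrix}
\begin{pmatrix}0&s\\-1/s&0\end{pmatrix}
\begin{pmatrix}\zeta&0\\0&1\end{pmatrix}.
$$
Apply the homomorphism to $G(\Bbbk(z))$ given by $x_\beta$ and ${\rm diag}(f,1)\mapsto f^\lambda$. Since $\beta$ and $\beta'$ are positive, we get $n(p)=\dot b^{-1}n_i(s)\dot b\,\zeta^\lambda$. This gives the type, and \eqref{eq:edge} follows from Lemma \ref{lem:sign}.

We have $(s_\beta z^\lambda)^2=z^{\lambda+\lambda'}$. This element has length $2N-2$, because $2\varpi_k^\vee-\alpha_k^\vee$ is dominant. So $\len(s_\beta z^\lambda)\ge N-1$. On the other hand $ab\cdot s_\beta z^\lambda=\tau$, and $(\mathbf a,\mathbf b)$ has $N-1$ letters.
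\end{proof}

\begin{lem}\label{lem:delete}
The charts $x_{\mathbf a}x_ix_{\mathbf b}Z_\sigma$ and $x_{\mathbf a}x_{\mathbf b}C$ are equivalent.
\end{lem}

\begin{proof}
Let $Z$ be $Z_\sigma$ or $C$. In $x_{\mathbf b}Z$, flip the last letter and swap it to the left past the remaining unbarred letters of $\mathbf b$. Repeat until all letters of $\mathbf b$ are barred. The result is $x_{\bar{\mathbf b}}(\dot bZ)$, where $\bar{\mathbf b}$ is $\mathbf b$ reversed and barred.

We check that the flips are allowed. Transported back to $Z$, each flip requires the root subgroup of $-\rho$ to fix $Z$ pointwise, where $\rho$ is an inversion of $b$. Such a $\rho$ is an inversion of $w_\lambda$ other than $\beta$. So the finite part of $\sigma^{-1}\rho$ is a positive root other than $\alpha_k$. The negatives of these roots generate a group which is normalized by $x_{\alpha_k}$. Thus \eqref{eq:fix} gives the requirement for both $Z_\sigma$ and $C$. Each flip keeps $\beta$ and $\beta'$ positive. So the new family is of the same kind for another vertex or edge, up to rescaling $\Delta$, and its type is conjugate to the old one and has the same length.

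The first chart thus becomes $x_{\mathbf a}x_ix_{\bar{\mathbf b}}(\dot bZ_\sigma)$, and the second becomes $x_{\mathbf a}x_{\bar{\mathbf b}}(\dot bC)$. Since $\dot bC=x_i(\dot bZ_\sigma)$, these are related by swaps.
\end{proof}

Apply the same construction to $\lambda'$ and $\beta'$. We get a chart $x_{\mathbf a'}x_{\mathbf b'}C'$, where $C'$ has coordinates $s'$ and $\Delta'$. By \eqref{eq:flip} and \eqref{eq:fix}, the families $C$ and $C'$ consist of the same points, and $\Delta'$ is a constant multiple of $\Delta/s$. In particular they have the same type, so $ab=a'b'$ and $\dot a\dot b=\dot a'\dot b'$. Comparing \eqref{eq:edge} for $C$ and $C'$ gives
$$
c^\lambda\alpha^\vee(s)^{-1}=c^{\lambda'}\alpha^\vee(s').
$$
Since $\alpha^\vee$ is injective, $s'=c/s$. This agrees with $\wt s'=\delta-\beta$. The forms agree as well, because $\omega(c/s,\Delta/s)=2d_k-d_k=d_k$. So $C=C'$ up to rescaling $\Delta$. Finally, braid moves take $(\mathbf a,\mathbf b)$ to $(\mathbf a',\mathbf b')$. Hence all word charts for one factor are equivalent.

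\subsection{Proof of Theorem \ref{thm:equiv} in general}
Fix $\sigma$, and write $\lambda=\lambda_1+\lambda'$ as in \eqref{eq:factor}. Let $Z^{(1)}_\sigma$ and $Z'_\sigma$ be the families (F1) for the first factor and for the remaining factors. Let $\bi$ and $\bi'$ be reduced words for $w_{\lambda_1}$ and $w_{\lambda'}$. By \eqref{eq:factor}, every word chart for $\sigma$ is equivalent to $x_{\tau_{k_1}(\bi')}x_\bi Z_\sigma$.

We claim that, up to rescaling the $\Delta_j$,
$$
x_\bi Z_\sigma=(x_\bi Z_\sigma^{(1)})*Z_\sigma'.
$$
Indeed, $g(p_1)=x_\bi(\mathbf t)\psi_1^{\lambda_1}u$ by Lemma \ref{lem:g}. The loop $u$ fixes $Z'_\sigma$ pointwise by \eqref{eq:fix}, and $\psi_1^{\lambda_1}$ multiplies its coordinates by constants. The forms agree by (F3).

Now move the letters of $\tau_{k_1}(\bi')$ through the first factor, starting with the last letter. To move a letter $\tau_{k_1}(i)$, we replace the chart of the first factor by an $i$-chart, using \S\ref{ssec:one}, and apply the passing move. We end with the product of a word chart of the first factor and the word chart $x_{\bi'}Z'_\sigma$. By induction on $m$, every word chart is equivalent to a product chart. By \S\ref{ssec:one}, all product charts for a given ordering are equivalent. Word charts do not depend on the ordering, so the first claim of the theorem follows.

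Given $i\in I$, choose $\sigma$ with $\langle\alpha_i,\lambda\rangle>0$. Then some reduced word for $w_\lambda$ ends in $i$, and $x_i^-$ fixes $Z_\sigma$ by \eqref{eq:fix}. Flipping this letter and swapping it to the front gives a chart $x_\ib Z$. \qed

\subsection{Proof of Theorem \ref{thm:seed}}\label{ssec:seedproof}
By Lemma \ref{lem:seed} it is enough to treat one product chart. Let $\bs$ be its seed.

We first bound $\bs$ from above. The variety $\Gr^*$ has Picard group $\Z^m$ and only constant invertible functions. So the complement of an open torus in it has exactly $N+m$ prime divisors. The same holds for the complement of our chart in $\tGr^*$. By Lemma \ref{lem:first}(2), at least $|I|$ of these divisors lie outside $\tX$. Hence
$$
|\bs|\le N+m-|I|.
$$

Let $\bs_0\subset\bs$ consist of the elements of weight zero in $M^\circ$, and let $\xi\colon M^\circ\to\Z$ be a homomorphism vanishing on $\bs_0$. It defines a grading. By \eqref{eq:mut} and \eqref{eq:ymut}, the degree zero monomials of every equivalent chart are homogeneous for this grading. In particular each $\chi_i$ is homogeneous, by Theorem \ref{thm:equiv} and Lemma \ref{lem:first}(3).

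We claim that $\xi=0$ if all the $\chi_i$ have $\xi$-degree zero. We have $\chi_i=\sum_j\chi_i(p_j)$, where the summands are Laurent polynomials in disjoint sets of variables without constant terms. So $\xi$ vanishes on every monomial of every $\chi_i(p_j)$. By \eqref{eq:feigin}, it vanishes on all the coordinates $t_r$. The chart of the $j$-th factor is an $i$-chart for some $i$. By \eqref{eq:chi}, the monomial $t/\gamma_i$ occurs in $\chi_i(p_j)$. By Lemma \ref{lem:moment} it contains $c_j$ with nonzero exponent. So $\xi(c_j)=0$, which proves the claim.

The homomorphisms $\xi$ therefore form a group of rank at most $|I|$. Since $M^\circ$ has rank $N+m$, the set $\bs_0$ generates a group of rank at least $N+m-|I|$. Comparing with the upper bound, we see that $\bs=\bs_0$, that its elements are independent, and that the $\nu_y$ and the $D_i$ account for all $N+m$ divisors. \qed

\end{document}
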